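\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Dil}{\operatorname{Dil}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\hn}{\widehat{\nu}}
\newcommand{\ds}{\widetilde{d\sigma}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{Magyar}{Magyar's formula in four dimensions}
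\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]

\title{The discrete spherical averages in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the discrete spherical maximal function is bounded on $\ell^2(\Z^3)$ when the supremum runs over the squared radii that are not divisible by $4$ and have all their prime factors in a fixed finite set. This covers the radii $b^j$ for every odd $b$, as well as non-lacunary sets such as $\{3^i5^j\}$, and it yields a pointwise ergodic theorem for $\Z^3$-actions. Earlier maximal theorems for infinite sets of lattice spheres need at least four dimensions. We show that in $\Z^2$ there are none, and that the exponent $2$ is optimal if Sophie Germain primes are as common as expected. The error term is handled by a power-saving bound for exponential sums over these spheres, proved by factoring quaternions. The main term is handled by a probabilistic argument which exploits the common factors of shifted primes.
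\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Spherical maximal functions, continuous and discrete}
For $d\geq3$, Stein's theorem \cite{Stein} bounds the spherical maximal function on $L^p(\R^d)$ when $p>d/(d-1)$. To describe its lattice version, put $S_\lambda=\{x\in\Z^d:|x|^2=\lambda\}$ for $\lambda\in\N$. When this set is not empty, let $\sigma_\lambda$ be the uniform probability measure on it. Given a set $\Lambda$ of such $\lambda$, define
\[
A_\lambda f=\sigma_\lambda*f,\qquad A^*_\Lambda f=\sup_{\lambda\in\Lambda}|A_\lambda f| .
\]
For $d\geq5$, Magyar, Stein and Wainger \cite{MSW} proved that $A_\N^*$ is bounded on $\ell^p(\Z^d)$ exactly when $p>d/(d-2)$. Ionescu \cite{Ion} added a restricted weak-type endpoint, and Magyar \cite{Mag02} proved the corresponding pointwise ergodic theorem.

\subsection{Sparse sets of radii}
In $\R^d$ the maximal function over a lacunary set of radii is bounded for all $p>1$ and all $d\geq2$, by work of C.~P.~Calder\'on \cite{Cal79} and Coifman--Weiss \cite{CW}. Hughes \cite{Hug} began the study of the discrete problem. Using radii built from primorials, he found infinite sets $\Lambda$ for which $A_\Lambda^*$ is bounded on $\ell^2(\Z^4)$. These were the first examples below dimension five. He also reported Zienkiewicz's discovery that arbitrarily thin sets can fail near $\ell^1$ for arithmetic reasons.

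For $d\geq5$, Cook \cite{Cook} then constructed sequences that work for all $p>1$, and Kesler, Lacey and Mena \cite{KLM} treated every lacunary sequence for $p>(d-2)/(d-3)$. Anderson and Madrid \cite{AM} obtained lacunary bounds in dimension four, and Cook and Hughes \cite{CH} considered forms of higher degree. More recent work concerns endpoint estimates for factorial sequences \cite{LLLS} and a conjectural description of the range of $p$ for general $\Lambda$ \cite{Hug26}, both for $d\geq5$. To our knowledge, no infinite set $\Lambda$ has been shown to give a bounded operator on $\ell^p(\Z^3)$ for any finite $p$.

\subsection{Two obstacles in dimension three}\label{sub:obstacles}
The standard approach writes $\widehat{\sigma_\lambda}$ as a main term, concentrated near rational points, plus an error term. Neither part can be estimated in the usual way when $d=3$.

First, the Kloosterman refinement bounds the error term by $\lambda^{-(d-3)/4+\epsilon}$ \cite{Mag07}. For $d=3$ this is worse than the trivial bound. Equidistribution theorems such as Duke's \cite{Duke} concern frequencies near rational points of small denominator, whereas a maximal inequality involves the whole torus.

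Second, the part of the main term with denominator $q$ has a maximal function of $\ell^2$ norm about $q^{1-d/2}$. For $d=3$ these norms are not even square summable. In \cite{Hug} one gains by asking the radii to occupy very few residue classes modulo most primes. A sequence such as $3^j$ does not have this property.

\subsection{Results of this paper}
For a finite set $\cS$ of primes, let $\Lambda_\cS$ be the set of all $\lambda\in\N$ which are sums of three squares, are not divisible by $4$, and have all their prime factors in $\cS$. Our main result is the following.

\begin{thm}\label{thm:main}
For every finite set $\cS$ of primes, $A^*_{\Lambda_\cS}$ is bounded on $\ell^p(\Z^3)$ for $2\leq p\leq\infty$.
\end{thm}

No lacunarity is assumed. If $\cS$ contains two odd primes, then the ratios of consecutive elements of $\Lambda_\cS$ tend to $1$. The hypothesis at the prime $2$ cannot be removed.

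\begin{cor}\label{cor:iff}
Let $\Lambda\subset\N$ be a set of sums of three squares whose prime factors lie in a fixed finite set. Then $A_\Lambda^*$ is bounded on $\ell^2(\Z^3)$ if and only if the powers of $2$ dividing the elements of $\Lambda$ are bounded. In particular, for an integer $b\geq2$, the maximal function over the radii $b^j$, $j\in\N$, is bounded on $\ell^2(\Z^3)$ if and only if $b$ is odd.
\end{cor}

The proof also gives a pointwise ergodic theorem.

\begin{cor}\label{cor:ergodic}
Let $(T^y)_{y\in\Z^3}$ be a measure preserving action on a probability space $X$ whose restriction to $W\Z^3$ is ergodic for every $W\in\N$. If $f\in L^2(X)$, then for almost every $x$,
\[
\frac1{\#S_\lambda}\sum_{y\in S_\lambda}f(T^yx)\longrightarrow\int_Xf\qquad\text{as $\lambda\to\infty$ in $\Lambda_\cS$.}
\]
\end{cor}

We overcome the first obstacle with a Weyl-type inequality. Write $\|\xi\|$ for the distance from $\xi$ to the nearest integer point, and define the \emph{height} of $\xi\in\T^3$ at scale $t$ by
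\[
H_t(\xi)=\min_{q\in\N}\,\big(q+t\|q\xi\|\big).
\]

\begin{thm}\label{thm:Weyl}
There is $\delta=\delta(\cS)>0$ such that $|\widehat{\sigma_\lambda}(\xi)|\lesssim H_{\sqrt\lambda}(\xi)^{-\delta}$ for all $\lambda\in\Lambda_\cS$ and $\xi\in\T^3$.
\end{thm}

The spheres in question are essentially orbits of quaternions. Factoring the quaternions relates each sphere to much smaller ones, and this drives an iteration modelled on the Linnik--Karatsuba proof of Vinogradov's mean value theorem \cite[Chapter 5]{Vau}.

For the second obstacle we treat many primes at once. Our radii may be well distributed modulo any single prime $\pp$. However, they occupy relatively few residue classes modulo the product of all primes of a given size, because the numbers $\pp-1$ have many common factors. The supremum can therefore take advantage of only a small proportion of these primes at each point.

Our last theorem shows that the dimension in Theorem~\ref{thm:main} is optimal, and that the exponent is very likely optimal too. Call a prime $\pp$ \emph{safe} if $(\pp-1)/2$ is prime, that is, a Sophie Germain prime. The Hardy--Littlewood conjecture predicts about $X/(\log X)^2$ safe primes up to $X$.

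\begin{thm}\label{thm:negative}
\begin{enumerate}
\item[(a)] If $d=2$ and $\Lambda$ is infinite, then $A_\Lambda^*$ is unbounded on $\ell^p(\Z^2)$ for every $p<\infty$.
\item[(b)] If $d=3$ and $\Lambda$ contains multiples of every power of $2$, then $A_\Lambda^*$ is unbounded on $\ell^p(\Z^3)$ for every $p<\infty$.
\item[(c)] Suppose that there is no $\epsilon>0$ for which the number of safe primes up to $X$ is $O(X^{1-\epsilon})$. Then for every odd $b\geq3$, the maximal function over the radii $b^j$ is unbounded on $\ell^p(\Z^3)$ for every $p<2$.
\end{enumerate}
\end{thm}

Part (c) is the only conditional result in the paper.

\subsection{Notations}
\begin{itemize}
\item $e(t)=e^{2\pi it}$. On $\Z^d$ we use $\widehat f(\xi)=\sum_xf(x)e(x\cdot\xi)$, and a tilde denotes the corresponding transform on $\R^d$. We use the same symbol for a convolution operator and its kernel.
\item $d\sigma_r$ is the uniform probability measure on the sphere of radius $r$ in $\R^3$, and $d\sigma=d\sigma_1$. Thus $|\ds(y)|\lesssim(1+|y|)^{-1}$.
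\item $\pp$ is always a prime, and $\widehat\Z=\prod_\pp\Z_\pp$ carries its Haar probability measure. The set of points of order exactly $q$ in $\T^3$ is $\cZ_q$.
\item $\Div(W)$ is the set of divisors of $W$, and $\Sigma(W)$ is their sum. The image of a measure $\nu$ under $x\mapsto hx$ is $\Dil_h\nu$.
\item Implicit constants may depend on $\cS$ and on fixed exponents such as $\epsilon$.
\end{itemize}

\subsection{Layout of the paper}
Section~\ref{sec:machinery} replaces the spheres by quaternion orbits and describes their Fourier transforms near rational points. The main term is bounded in Section~\ref{sec:main}, where the principal result is Lemma~\ref{lem:main}. The error term is bounded in Section~\ref{sec:error}, where the principal result is Lemma~\ref{lem:error}. These two sections can be read independently once the main term has been defined. Section~\ref{sec:proofs} deduces the positive results, Section~\ref{sec:negative} proves Theorem~\ref{thm:negative}, and Section~\ref{sec:conclusion} lists some questions.

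\section{Quaternions and the Kloosterman refinement}\label{sec:machinery}

Until the end of Section~\ref{sec:proofs} we fix $\cS$, assume as we may that $2\in\cS$, and put $s=\#\cS$. Let $\cN$ be the set of odd positive integers with all prime factors in $\cS$. Each $\lambda\in\Lambda_\cS$ has the form $cn^2$ with $n\in\cN$ and $c$ squarefree. Only finitely many $c$ occur, so we fix $c$ and write $r=n\sqrt c$ for the radius.

\subsection{Spheres as quaternion orbits}
Let $\cL=\Z^4$ be the ring of quaternions with integer coordinates, and identify $\Z^3$ with the pure quaternions in $\cL$. Let $\cQ_n=\{\alpha\in\cL:|\alpha|^2=n\}$. By Jacobi's theorem $\#\cQ_n=8\Sigma(n)$ for odd $n$, and this is comparable to $n$ on $\cN$. Put $R_\alpha x=\alpha x\bar\alpha$. For $\alpha\in\cQ_n$, the integer matrix $R_\alpha$ is $n$ times a rotation. Given $x_0\in S_c$, define
\[
\nu_n=\nu_{n,x_0}=\text{the distribution of $R_\alpha x_0$ when $\alpha$ is uniform on $\cQ_n$.}
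\]

For odd $\pp$ we identify $\cL\otimes\Z_\pp$ with the $2\times2$ matrices over $\Z_\pp$, so that the norm becomes the determinant. Attach to $\alpha\in\cQ_n$ the lattices $\alpha\Z_\pp^2$, $\pp\mid n$. Two quaternions give the same lattices exactly when they differ on the right by one of the eight units. There are $\Sigma(n)$ families of sublattices $L_\pp\subset\Z_\pp^2$ whose indices have product $n$. Hence each family comes from exactly eight elements of $\cQ_n$. The next two lemmas rest on classical identities of Eichler and Hecke, which we verify in this language.

\begin{lemma}\label{lem:Eichler}
For $n\in\cN$, with $\mu$ the M\"obius function,
\begin{equation}\label{eq:Eichler}
\mathbf 1_{S_{cn^2}}=\sum_{h\mid n}\mu(h)\Big(\frac{-c}h\Big)\Sigma(n/h)\sum_{x_0\in S_c}\Dil_h\nu_{n/h,x_0}.
\end{equation}
Thus $\sigma_{cn^2}$ is a combination of $O(1)$ measures $\Dil_h\nu_{n/h,x_0}$ with $h=O(1)$. The coefficients are $O(1)$ and have sum $1$.
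\end{lemma}

\begin{proof}
The right side is supported on $S_{cn^2}$. Take $y$ in this set and put $z=y/n$, so that $z^2=-c$. The value at $y$ of $\Sigma(n/h)\sum_{x_0}\Dil_h\nu_{n/h,x_0}$ is one eighth of the number of $\alpha\in\cQ_{n/h}$ with $\alpha^{-1}z\alpha\in\cL$. This is the number of families of $z$-stable lattices $L_\pp\subset\Z_\pp^2$, $\pp\mid n$, whose indices have product $n/h$.

Let $\pp^j\,\|\,n$ and $\chi=(\frac{-c}{\pp})$. Let $k\geq0$ be least such that $\pp^kz$ is integral at $\pp$, so that $k\leq j$. The largest $z$-stable sublattice is $\{v\in\Z_\pp^2:zv\in\Z_\pp^2\}$. It has index $\pp^k$, as one sees from the elementary divisors of $\pp^kz$. It is free of rank one over $\Z_\pp[z]$, which is a maximal order because $\pp$ is odd and $c$ is squarefree. Counting ideals, the number of stable lattices of index $\pp^a$ is $\rho(a-k)$, where $\rho(t)=1+\chi+\dots+\chi^t$ for $t\geq0$ and $\rho(t)=0$ for $t<0$. So the right side of \eqref{eq:Eichler} at $y$ is a product of factors $\rho(j-k)-\chi\rho(j-k-1)=1$.

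Summing \eqref{eq:Eichler} over $\Z^3$ gives $\#S_{cn^2}\geq n$, and the last assertions follow.
\end{proof}

From now on $x_0$ is fixed and we work with $\nu_n$.

\begin{lemma}\label{lem:factor}
Let $0<\gamma\leq1/(2s)$, let $n\in\cN$ be large, and put $Y=n^\gamma$. There are divisors $u_0,u_1\eqsim Y$ of $n$ and random integer matrices $B_0,B_1$ with $B_iB_i^{\mathsf T}=u_i^2I$ such that
\begin{equation}\label{eq:factor}
|\hn_n(\xi)|\lesssim\sum_{i=0,1}\E\,\big|\hn_{n/u_i}(B_i^{\mathsf T}\xi)\big|\qquad(\xi\in\T^3).
\end{equation}
Moreover $\mathbb P(B_i^{\mathsf T}v=v')\lesssim Y^{-1/2}$ for all $v,v'\in\R^3$ with $v\neq0$.
\end{lemma}

\begin{proof}
Choose $\pp^j\,\|\,n$ with $\pp^j\geq Y^2$, and then $1\leq a<j$ with $\pp^a\eqsim Y$. Put $h_n=\frac18\mathbf 1_{\cQ_n}$. For multiplicative convolution on $\cL$ we have the Hecke relation
\[
h_n=h_{\pp^a}*h_{n/\pp^a}-\pp\,\Dil_\pp\big(h_{\pp^{a-1}}*h_{n/\pp^{a+1}}\big).
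\]
Indeed, let $\beta\in\cQ_n$ have elementary divisors $\pp^k\mid\pp^{j-k}$ at $\pp$. Then $8\,h_{\pp^a}*h_{n/\pp^a}(\beta)$ counts the subgroups of index $\pp^a$ in $\Z/\pp^k\times\Z/\pp^{j-k}$. There are $1+\pp+\dots+\pp^{\min(a,j-a,k)}$ of these, and the second term removes all summands but the first.

Take $u_i=\pp^{a+i}$ and $B_i=\pp^{2i}R_\alpha$ with $\alpha$ uniform on $\cQ_{\pp^{a-i}}$. Since $R_{\alpha\beta}=R_\alpha R_\beta$, we obtain \eqref{eq:factor}. The real quaternions of norm $\pp^{a-i}$ for which $\bar\alpha v\alpha$ has a given value lie on a circle of radius $O(Y^{1/2})$. Such a circle contains $O(Y^{1/2})$ lattice points, while $\#\cQ_{\pp^{a-i}}\gtrsim Y$.
\end{proof}

\subsection{The major arcs}
Let $\omega_{n,\pp}$ be the limit, as $k\to\infty$, of normalized Haar measure on $\{\alpha\in\Z_\pp^4:|\alpha|^2\equiv n\bmod\pp^k\}$. For locally constant $\Phi$,
\begin{equation}\label{eq:Leray}
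\mathfrak S_\pp(n)\int\Phi\,d\omega_{n,\pp}=\sum_{\theta\in\Q_\pp/\Z_\pp}e(-n\theta)\int_{\Z_\pp^4}\Phi(\alpha)e(\theta|\alpha|^2)\,d\alpha .
\end{equation}
Here $\mathfrak S_\pp(n)$ is the usual local density for four squares, which is at least $1/2$ because $n$ is odd. Put $\omega_n=\prod_\pp\omega_{n,\pp}$. Let $\nu_n^{\rm loc}$ be the image of $\omega_n$ under $\alpha\mapsto R_\alpha x_0$. This is a product measure on $\widehat\Z^3$, and we denote its Fourier coefficients by
\[
G_n(\zeta)=\int e(\zeta\cdot x)\,d\nu_n^{\rm loc}(x),\qquad\zeta\in(\Q/\Z)^3 .
\]

Although the Kloosterman refinement says nothing in three dimensions, we can apply it to the quaternions. Let $\omega_\infty$ be the uniform probability measure on the unit sphere in $\R^4$. Let $\Psi$ be a suitable smooth function supported in $[-\frac14,\frac14]^4$ and equal to $1$ on $[-\frac18,\frac18]^4$.

\begin{Magyar}[{\cite[Lemma 1 and (1.13)]{Mag07}; see also \cite[Section 2]{Hug}}]
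Uniformly in $\xi$,
\[
\frac1n\sum_{\alpha\in\cQ_n}e(\alpha\cdot\xi)=\pi^2\sum_{q\leq\sqrt n}\sum_{l\in\Z^4}K(q,n;l)\,\Psi(q\xi-l)\,\widetilde{\omega_\infty}\big(\sqrt n(\xi-l/q)\big)+O(n^{-1/4+\epsilon}),
\]
where
\[
K(q,n;l)=q^{-4}\sum_{a\in(\Z/q)^\times}\sum_{b\in(\Z/q)^4}e\Big(\frac{a(|b|^2-n)+b\cdot l}q\Big)
\]
satisfies the Weil bound $|K(q,n;l)|\lesssim q^{-3/2+\epsilon}(q_{odd},n)^{1/2}q_{even}^{1/2}$. Here $q_{even}$ is the largest power of $2$ dividing $q$, and $q_{odd}=q/q_{even}$.
\end{Magyar}

\begin{lemma}\label{lem:major}
If $n\in\cN$, $\zeta\in\cZ_q$, $\beta\in\R^3$ and $H=q(1+n|\beta|)$, then
\[
\hn_n(\zeta+\beta)=G_n(\zeta)\,\ds(r\beta)+O(H^8n^{-1/9}).
\]
\end{lemma}

\begin{proof}
We first show that for $\kappa\in\T^4$ of order $q$ and $y\in\R^4$,
\begin{equation}\label{eq:four}
\E_{\alpha\in\cQ_n}\,e\Big(\alpha\cdot\kappa+\frac{\alpha\cdot y}{\sqrt n}\Big)=\widehat{\omega_n}(\kappa)\,\widetilde{\omega_\infty}(y)+O\big(q^3(1+|y|)^3n^{-1/9}\big).
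\end{equation}
We may assume that $n$ is large and $q(1+|y|)\leq n^{1/20}$. Apply Magyar's formula at $\xi=\kappa+y/\sqrt n$, and call its summation variables $q',l$. The Weil bound gives
\[
\sum_{q'>Z}\max_l|K(q',n;l)|\lesssim n^\epsilon Z^{-1/2+\epsilon}\qquad(Z\geq1),
\]
so the terms with $q'>n^{1/4}$ contribute $O(n^{-1/9})$. If $q'\leq n^{1/4}$ and $l/q'\neq\kappa$, then $|\xi-l/q'|\geq\frac12n^{-3/10}$. The decay $|\widetilde{\omega_\infty}(y)|\lesssim|y|^{-3/2}$ makes these terms negligible too.

In the remaining terms $\Psi=1$. Up to $O(n^{-1/9})$ they add up to $\pi^2\widetilde{\omega_\infty}(y)\sum_{q\mid q'}K(q',n;q'\kappa)$. By \eqref{eq:Leray}, this series has the Euler product $\widehat{\omega_n}(\kappa)\prod_\pp\mathfrak S_\pp(n)$; note that the $\theta$ whose denominator is not a multiple of $q$ contribute nothing. Dividing by the case $\xi=0$, and using $\#\cQ_n\geq8n$, we get \eqref{eq:four}.

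Now $\alpha\mapsto e(\zeta\cdot R_\alpha x_0)$ is a combination of characters modulo $q$ whose coefficients have $\ell^1$ norm at most $q^2$. On the unit sphere of $\R^4$, after inserting a smooth cutoff, we can write
\[
e(n\beta\cdot R_zx_0)=\int a(y)e(y\cdot z)\,dy,\qquad|a(y)|\lesssim(1+n|\beta|)^8(1+|y|)^{-8}.
\]
Apply \eqref{eq:four} to each term. The image of $\omega_\infty$ under $z\mapsto nR_zx_0$ is $d\sigma_r$, and the lemma follows.
\end{proof}

\subsection{The local factors}
Let $w$ be the multiplicative function with $w(\pp^k)=\pp^{-k}$ for $\pp\notin\cS$ and $w(\pp^k)=C\pp^{-k/2}$ for $\pp\in\cS$. Here $k\geq1$ and $C$ is a large constant.

\begin{lemma}\label{lem:local}
\begin{enumerate}
\item[(a)] For every $q$ there are sequences $(a_\rho(n))_\rho$ and $(g_\rho(\zeta))_\rho$ such that, for all $n\in\cN$ and $\zeta\in\cZ_q$,
\[
G_n(\zeta)=\sum_\rho a_\rho(n)g_\rho(\zeta),\qquad\sum_\rho|a_\rho(n)|^2\leq1,\qquad\sum_\rho|g_\rho(\zeta)|^2\leq w(q).
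\]
In particular $|G_n(\zeta)|\lesssim q^{-1/4}$.
\item[(b)] If $\pp\notin\cS$, then $\nu_n^{\rm loc}$ reduces modulo $\pp^k$ to the uniform measure on the solutions of $|x|^2\equiv cn^2$. Moreover $|G_n(\zeta)|\leq2/(\pp-1)$ for $\zeta\in\cZ_\pp$.
\end{enumerate}
\end{lemma}

\begin{proof}
By taking tensor products, it is enough to prove (a) for $q=\pp^k$. Write $\zeta=m/q$ with $\pp\nmid m$.

Suppose that $\pp\notin\cS$. The measure $\omega_{n,\pp}$ is invariant under left multiplication by $SL_2(\Z_\pp)$. This group acts transitively by conjugation on the traceless matrices of determinant $cn^2$, since $cn^2$ is a unit and units are norms from an unramified quadratic algebra. With Hensel's lemma this gives the first claim in (b). The congruence has $N=q^2(1\pm1/\pp)$ solutions, and
\[
G_n(m/q)=\frac{q^2}N\sum_{a\in(\Z/q)^\times}e\Big(\frac{-acn^2}q\Big)\cdot q^{-3}\sum_{x\bmod q}e\Big(\frac{a|x|^2+m\cdot x}q\Big).
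\]
The normalized Gauss sums have modulus $q^{-3/2}$, and $q^2/N\leq q/\varphi(q)$. This gives (a). For $q=\pp$ the sum over $a$ is $\pp^{-3/2}$ times a Sali\'e sum, up to a unimodular factor. The Sali\'e sum is at most $2\sqrt\pp$, which completes (b).

Suppose now that $\pp\in\cS$. By \eqref{eq:Leray},
\[
G_n(\zeta)=\mathfrak S_\pp(n)^{-1}\sum_{\theta\in\Q_\pp/\Z_\pp}e(-n\theta)g(\theta),\qquad g(\theta)=\int_{\Z_\pp^4}e\big(\theta|\alpha|^2+\zeta\cdot R_\alpha x_0\big)\,d\alpha .
\]
Let $Q$ be the larger of $q$ and the denominator of $\theta$, and write $\theta=t/Q$, $\zeta=m'/Q$. The phase is $Q^{-1}\langle(t+L)\alpha,\alpha\rangle$, where $L\alpha=\overline{m'}\alpha x_0$. The integer matrix $L$ is symmetric and traceless, and $L^2=c|m'|^2$. So $\det(t+L)=\Delta^2$ with $\Delta=t^2-c|m'|^2$. Squaring the Gauss sum gives
\[
|g(\theta)|^2\leq Q^{-4}\,\#\{v\bmod Q:2(t+L)v\equiv0\}\lesssim Q^{-4}\pp^{2v_\pp(\Delta)} .
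\]
If $Q>q$, then $\Delta$ is a unit and $|g(\theta)|^2\lesssim Q^{-4}$. If $Q=q$, we may change $m'=m$ modulo $q$. Adding $\pp q$ to a coordinate prime to $\pp$ changes $\Delta$ by a number of valuation at most $k+3$. So we can arrange that $v_\pp(\Delta)\leq k+3$, and hence $|g(\theta)|\lesssim q^{-2}(\Delta,q)$. For $j\leq k$, there are $O(q\pp^{-j/2})$ classes $t\bmod q$ with $\pp^j\mid\Delta$. Therefore $\sum_{t\bmod q}|g(t/q)|^2\lesssim q^{-3/2}$.

Give $\theta$ the weight $\varpi_\theta=q$ if $Q=q$, and $\varpi_\theta=Q^2$ otherwise. Then $\sum\varpi_\theta^{-1}\leq2$ and $\sum\varpi_\theta|g(\theta)|^2\lesssim q^{-1/2}$. This gives (a), with $g_\theta(\zeta)$ a constant multiple of $\varpi_\theta^{1/2}g(\theta)$.
\end{proof}

\section{The main term}\label{sec:main}

Fix a smooth function $0\leq\psi\leq1$ on $\R^3$ which is supported in $|\beta|\leq1$ and equals $1$ for $|\beta|\leq1/2$. For a finite set $\cD\subset\N$ and large $n$, let $C_n^\cD$ be the convolution operator with multiplier
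\[
\widehat{C_n^\cD}(\xi)=\sum_{q\in\cD}\sum_{\zeta\in\cZ_q}G_n(\zeta)\,\psi\big(\sqrt n(\xi-\zeta)\big)\,\ds\big(r(\xi-\zeta)\big),
\]
where $\xi-\zeta$ is represented in $[-\frac12,\frac12)^3$. We group the radii into blocks by setting
\[
P_i=2^{2^i},\qquad W_i=(P_i!)^{P_i},\qquad Q_i=P_i^{20s},\qquad\cN_i=\{n\in\cN:P_i^4<\log n\leq P_{i+1}^4\},
\]
and $\cN_{\geq i}=\bigcup_{j\geq i}\cN_j$. Note that $\log W_i\leq P_i^3$ and $\#\cN_i\lesssim P_i^{8s}$. Write $C_n^{[i]}$ for $C_n^{\Div(W_i)}$. Our main term is
\[
C_n=C_n^{\cD_i}\quad\text{for }n\in\cN_i,\qquad\text{where }\cD_i=\Div(W_i)\cup\{1,\dots,Q_i\}.
\]
Highly composite moduli such as $W_i$ have been used in this way since Bourgain's work \cite{Bou89}; see also \cite{Cook,KLM}. This section is devoted to the following estimates.

\begin{lemma}\label{lem:main}
For all large $i$,
\[
\Big\|\sup_{n\in\cN_{\geq i}}|C_n^{[i]}f|\Big\|_{\ell^2}\lesssim\|f\|_{\ell^2},\qquad
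\Big\|\sup_{n\in\cN_{\geq i}}|(C_n-C_n^{[i]})f|\Big\|_{\ell^2}\lesssim2^{-i/3}\|f\|_{\ell^2}.
\]
\end{lemma}

\subsection{A maximal inequality on $\widehat\Z^3$}
Let $U_nf=\nu_n^{\rm loc}*f$. For $\cD\subset\N$ and $\cN'\subset\cN$, let $\eta(\cD;\cN')$ be the best constant in
\[
\Big\|\sup_{n\in\cN'}|U_nf|\Big\|_{L^2(\widehat\Z^3)}\leq\eta(\cD;\cN')\,\|f\|_{L^2(\widehat\Z^3)}
\]
for trigonometric polynomials $f$ with frequencies in $\bigcup_{q\in\cD}\cZ_q$. We omit $\cN'$ when it equals $\cN$. For any fixed $\cN'$ the following three rules hold. First, orthogonality and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:rule1}
\eta\Big(\bigcup_j\cD^j\Big)^2\leq\sum_j\eta(\cD^j)^2 .
\end{equation}
Second, if $q$ is coprime to every element of $\cD$, then
\begin{equation}\label{eq:rule2}
\eta(q\cD)^2\leq w(q)\,\eta(\cD)^2,\qquad\text{and in particular }\eta(\{q\})^2\leq w(q).
\end{equation}
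To see this, write $U_n=U_n'U_n''$, where $U_n'$ acts on the coordinates at the primes dividing $q$ and $U_n''$ acts on the others. Lemma~\ref{lem:local}(a) gives $|U_nf|^2\leq\sum_\rho|U_n''f_\rho|^2$, where $f_\rho$ is obtained from $f$ by the multiplier $g_\rho$. The $f_\rho$ do not depend on $n$, and $\sum_\rho\|f_\rho\|^2\leq w(q)\|f\|^2$.

Third, suppose that $\mathcal G$ consists of all integers composed of a given set of primes, none of which divides an element of $\cD$. Then
\begin{equation}\label{eq:rule3}
\eta(\mathcal G\cD)\leq\eta(\mathcal G)\,\eta(\cD).
\end{equation}
Indeed, split $U_n=U_n'U_n''$ according to this set of primes. Since $U_n'$ is positive, we have $|U_nf|\leq U_n'(\sup_{n'}|U_{n'}''f|)$.

For a set $\cK$ of primes of size $P$, these rules give $\eta(\cK)^2\lesssim\#\cK/P$. The next proposition does better when the radii occupy few residue classes.

\begin{prop}\label{prop:primes}
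Let $P>\max\cS$ be an integer, and let $\cK$ be a set of primes in $(P,2P]$. If $\cN'$ meets at most $N$ residue classes modulo $\prod_{\pp\in\cK}\pp$, then
\[
\eta(\cK;\cN')^2\lesssim\frac1P\Big(1+\frac{\log N}{\log P}+\frac{\#\cK}{P^{1/4}}\Big).
\]
\end{prop}

\begin{proof}
Write $f=\sum_{\pp\in\cK}f_\pp$, where $f_\pp$ has frequencies in $\cZ_\pp$, and put $a_\pp=\|f_\pp\|_2$. We regard $X_\pp(n)=U_nf_\pp$ as a random variable on $\widehat\Z^3$. It depends only on $x\bmod\pp$ and $n\bmod\pp$, so variables attached to different primes are independent. Put $Z_\pp=\sup_n|X_\pp(n)|$. By Lemma~\ref{lem:local}(b) and \eqref{eq:rule2},
\[
\E|X_\pp(n)|^2\leq4P^{-2}a_\pp^2,\qquad\E Z_\pp^2\leq P^{-1}a_\pp^2 .
\]
Let $T(n)$ be the number of $\pp\in\cK$ with $|X_\pp(n)|>P^{-3/4}a_\pp$, and let $T=\max_{n\in\cN'}T(n)$. Each prime is counted in $T(n)$ with probability at most $4P^{-1/2}$. By independence,
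\[
\E P^{T/4}\leq N(1+4P^{-1/4})^{\#\cK}.
\]
Jensen's inequality now gives $\E T\lesssim\log N/\log P+P^{-1/4}\#\cK$.

Separating the primes counted by $T(n)$ from the rest, and applying Cauchy--Schwarz to both groups, we find
\[
\sup_{n\in\cN'}|U_nf|^2\leq2T\sum_\pp Z_\pp^2+2P^{-3/2}\,\#\cK\sum_\pp a_\pp^2 .
\]
Let $T_\pp$ be defined like $T$, but with the prime $\pp$ left out. Then $T_\pp\leq T\leq1+T_\pp$, and $T_\pp$ is independent of $Z_\pp$. Hence $\E(TZ_\pp^2)\leq(1+\E T)P^{-1}a_\pp^2$. Summing over $\pp$ finishes the proof.
\end{proof}

\begin{prop}\label{prop:adelic}
We have $\eta(\N)<\infty$, and $\eta(\N\setminus\Div(W_i))^2\lesssim i\,2^{-i}$ for large $i$.
\end{prop}

\begin{proof}
Let $L(X)$ be the least common multiple of the numbers $\pp-1$ with $\pp\leq X$. We claim that
\begin{equation}\label{eq:lcm}
\log L(X)\lesssim\frac{X\log\log X}{\log X}.
\end{equation}
The argument goes back to Erd\H os \cite{Erd}. We have $\log L(X)=\sum\log\ell$, summed over the prime powers $\ell^k$ that divide $L(X)$. Higher powers, and primes $\ell\leq X/\log X$, contribute $O(X/\log X)$. For every other $\ell$ there is $t\leq\log X$ such that $t\ell+1$ is a prime not exceeding $X$. For each $t$, the upper bound sieve \cite[Theorem 3.12]{HR} allows only $O(X/(\varphi(t)\log^2X))$ such primes $\ell$. Summing over $t$ and multiplying by $\log X$ proves \eqref{eq:lcm}.

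For large $j$, let $\cK_j$ be the set of primes in $(2^j,2^{j+1}]$. Modulo their product, $\cN$ lies in a group with at most $s$ generators, each of order dividing $L(2^{j+1})$. So Proposition~\ref{prop:primes} applies with $N=L(2^{j+1})^s$, and \eqref{eq:lcm} gives
\[
\eta(\cK_j)^2\lesssim j^{-2}\log j .
\]
Let $\mathcal F_j$ be the set of $q>1$ composed of primes in $\cK_j$. Since $\sum_{\pp\in\cK_j}1/\pp\lesssim1/j$, the composite $q\in\mathcal F_j$ satisfy $\sum w(q)\lesssim j^{-2}$. Therefore $\eta(\mathcal F_j)^2\lesssim j^{-2}\log j$ as well.

Let $\mathcal G_j$ be the set of positive integers with no prime factor above $2^j$. Each $\eta(\mathcal G_j)$ is finite, because $\sum_{q\in\mathcal G_j}w(q)\lesssim j$. Since $\mathcal G_{j+1}=\mathcal G_j\cup\mathcal G_j\mathcal F_j$, the rules \eqref{eq:rule1} and \eqref{eq:rule3} give
\[
\eta(\mathcal G_{j+1})^2\leq\eta(\mathcal G_j)^2\big(1+\eta(\mathcal F_j)^2\big).
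\]
The infinite product converges, so $\eta(\N)<\infty$. The same rules then give
\[
\eta(\N\setminus\mathcal G_{2^i})^2\lesssim\sum_{j\geq2^i}\eta(\mathcal F_j)^2\lesssim i\,2^{-i}.
\]
Finally, if $q\in\mathcal G_{2^i}$ does not divide $W_i$, then some prime $\pp\leq P_i$ occurs in $q$ with exponent greater than $P_i$. The sum of $w(q)$ over these $q$ is $O(P_i2^{-P_i/2}\log P_i)$, which is negligible.
\end{proof}

\subsection{Transference}
We return to $\Z^3$ by a variant of the sampling principle of \cite{MSW}.

\begin{prop}\label{prop:transfer}
Let $\cD\subset\Div(W)$ and $n_0\geq(2W)^{10}$. If every element of $\cN'$ is at least $n_0$, then
\[
\Big\|\sup_{n\in\cN'}|C_n^\cD f|\Big\|_{\ell^2}^2\lesssim\eta(\cD;\cN')^2\sum_{q\in\cD}\sum_{\zeta\in\cZ_q}\int_{|\beta|\leq n_0^{-1/2}}|\widehat f(\zeta+\beta)|^2\,d\beta .
\]
The balls that appear here are disjoint, so the double sum is at most $\|f\|_{\ell^2}^2$.
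\end{prop}

\begin{proof}
For $x\in\R^3$ and $y\in(\Z/W)^3$ put
\[
F(x,y)=\sum_{q\in\cD}\sum_{\zeta\in\cZ_q}e(-\zeta\cdot y)\int_{|\beta|\leq n_0^{-1/2}}\widehat f(\zeta+\beta)e(-\beta\cdot x)\,d\beta,\qquad F^*=\sup_{n\in\cN'}|U_nF|,
\]
where $U_n$ acts in the variable $y$. By Plancherel's theorem, $\E_y\int|F|^2\,dx$ equals the double sum in the statement. Also $\E_y|F^*|^2\leq\eta(\cD;\cN')^2\,\E_y|F|^2$ for every $x$.

Let $k_n$ be the function on $\R^3$ with Fourier transform $\psi(\sqrt n\beta)\ds(r\beta)$. If $x\in\Z^3$ and $x\equiv y\bmod W$, then
\[
C_n^\cD f(x)=\big(k_n*U_nF(\cdot,y)\big)(x).
\]
Put $\Phi_n(z)=n^{-3/2}(1+|z|/\sqrt n)^{-4}$. We have $|k_n(z)|\lesssim\Phi_n*d\sigma_r(z')$ whenever $|z-z'|\leq2W$. Hence, for every $x'\in x+[0,W)^3$,
\[
\sup_{n\in\cN'}|C_n^\cD f(x)|\lesssim M_{HL}M_{sph}\big(F^*(\cdot,y)\big)(x').
\]
Here $M_{HL}$ and $M_{sph}$ are the Hardy--Littlewood and spherical maximal operators. Both are bounded on $L^2(\R^3)$, the second by Stein's theorem. Square, average over $x'$, and sum over $x\equiv y$. The result is $O(W^{-3}\int|F^*(x',y)|^2\,dx')$, and it remains to sum over $y$.
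\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}
For large $j$, the elements of $\cN_{\geq j}$ exceed $\exp(P_j^4)\geq(2W_j)^{10}$. So Propositions~\ref{prop:adelic} and \ref{prop:transfer} give the first inequality of the lemma, and also
\[
\Big\|\sup_{n\in\cN_{\geq j}}|(C_n^{[j]}-C_n^{[j-1]})f|\Big\|_{\ell^2}\lesssim(j2^{-j})^{1/2}\|f\|_{\ell^2}.
\]
Let $\mathcal E_j$ be the set of $q\leq Q_j$ that do not divide $W_j$. For $n\in\cN_j$ with $j\geq i$,
\[
C_n-C_n^{[i]}=\sum_{i<j'\leq j}\big(C_n^{[j']}-C_n^{[j'-1]}\big)+C_n^{\mathcal E_j}.
\]
The second inequality will therefore follow by summation from
\begin{equation}\label{eq:middle}
\Big\|\sup_{n\in\cN_j}|C_n^{\mathcal E_j}f|\Big\|_{\ell^2}\lesssim P_j^{-1/10}\|f\|_{\ell^2}.
\end{equation}

The least common multiple of $\mathcal E_j$ is too large for Proposition~\ref{prop:transfer}. We split $\mathcal E_j$ into small classes with a common factor, in the spirit of Ionescu and Wainger \cite{IW}. Write $P=P_j$ and $Q=Q_j$, and note that $\sum_{q\leq Q}w(q)\lesssim\log P$. The exponents in the factorization of any $q\leq Q$ are $O(\log P)$. So the largest prime factor $\pp$ of any $q\in\mathcal E_j$ exceeds $P$.

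If $\pp^2\mid q$, we let $\{q\}$ be a class by itself. For these $q$ we have $\sum w(q)\lesssim P^{-1}\log P$.

Otherwise $q=q'\pp$, where all prime factors of $q'$ are smaller than $\pp$. Fix $q'$ and a power of two $P'$ with $P\leq P'\leq Q$. Divide the primes $\pp\in(P',2P']$ that occur with $q'$ into $O(P'P^{-1/4})$ sets $\cK$, each with at most $P^{1/4}$ elements. The sets $q'\cK$ are our remaining classes. Since $\log\#\cN_j\lesssim\log P$, Proposition~\ref{prop:primes} and \eqref{eq:rule2} give
\[
\eta(q'\cK;\cN_j)^2\lesssim w(q')/P'.
\]
Summing over all classes $\cD$, we obtain
\[
\sum_\cD\eta(\cD;\cN_j)^2\lesssim P^{-1}\log P+P^{-1/4}(\log P)^2\lesssim P^{-1/5}.
\]
Each class has least common multiple at most $Q^{1+P^{1/4}}$, so Proposition~\ref{prop:transfer} applies to it with $n_0=\exp(P^4)$. The balls of radius $n_0^{-1/2}$ around the points of order at most $Q$ are disjoint. Adding the bounds for the classes and using Cauchy--Schwarz gives \eqref{eq:middle}.\qed

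\section{The error term}\label{sec:error}

Put $E_nf=\nu_n*f-C_nf$. We now prove the following.

\begin{lemma}\label{lem:error}
For all large $i$, we have $\big\|\sup_{n\in\cN_{\geq i}}|E_nf|\big\|_{\ell^2}\lesssim P_i^{-1}\|f\|_{\ell^2}$.
\end{lemma}

The work lies in finding a power saving for $\hn_n$ on the minor arcs. We first prove a nearly sharp mean value estimate and then convert it into a pointwise bound. Lemmas~\ref{lem:major} and \ref{lem:local}(a) supply the starting point:
\begin{equation}\label{eq:majordecay}
|\hn_n(\zeta+\beta)|\lesssim H^{-1/4}\qquad\text{if }\zeta\in\cZ_q\text{ and }H=q(1+n|\beta|)\lesssim n^{1/100}.
\end{equation}

\subsection{A mean value estimate}
Let $I_k(n)=\int_{\T^3}|\hn_n(\xi)|^{2k}\,d\xi$. The frequencies near $0$ show that $I_k(n)\gtrsim n^{-3}$.

\begin{prop}\label{prop:mean}
For every $\epsilon>0$ there is $k\in\N$ such that $I_k(n)\lesssim n^{-3+\epsilon}$ for all $n\in\cN$.
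\end{prop}

\begin{proof}
Let $n$ be large, and apply Lemma~\ref{lem:factor} with $\gamma=1/(200s)$. By \eqref{eq:factor} and Jensen's inequality,
\[
I_{k+10}(n)\lesssim\sum_{i=0,1}\E\int_{\T^3}|\hn_n(\xi)|^{20}\,|\hn_{n/u_i}(B_i^{\mathsf T}\xi)|^{2k}\,d\xi .
\]
Fix $u=u_i$ and a value $B$ of $B_i$. Let $\Gamma$ be the kernel of $B^{\mathsf T}$ on $\T^3$. It has $u^3$ elements, and their orders divide $u^2\lesssim n^{1/100}$. The second factor in the integrand is $\Gamma$-invariant, so we may average the first factor over $\Gamma$. The function $|\hn_n|^{20}$ has nonnegative Fourier coefficients. Together with \eqref{eq:majordecay}, this gives
\[
\frac1{u^3}\sum_{\zeta\in\Gamma}|\hn_n(\xi+\zeta)|^{20}\leq\frac1{u^3}\sum_{\zeta\in\Gamma}|\hn_n(\zeta)|^{20}\lesssim\frac1{u^3}\sum_{q\geq1}q^3\cdot q^{-5}\lesssim\frac1{u^3}.
\]
Since $B^{\mathsf T}$ preserves Haar measure on $\T^3$, we conclude that
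\[
n^3I_{k+10}(n)\lesssim\sum_{i=0,1}(n/u_i)^3I_k(n/u_i).
\]
Thus a bound $n^3I_k(n)\lesssim n^t$ on $\cN$ implies the bound $n^3I_{k+10}(n)\lesssim n^{(1-\gamma)t}$ on $\cN$. Start from $I_1(n)\leq1$ and iterate $O_\epsilon(1)$ times.
\end{proof}

\subsection{The minor arcs}
The next argument resembles the last step in the work of Bourgain, Furman, Lindenstrauss and Mozes on random walks on the torus \cite{BFLM}, where concentration of an orbit forces a rational approximation.

\begin{prop}\label{prop:minor}
There is $\delta>0$ such that $|\hn_n(\xi)|\lesssim n^{-\delta}$ whenever $n\in\cN$ and $H_n(\xi)>n^{1/100}$.
\end{prop}

\begin{proof}
Put $\gamma=1/(400s)$ and $Y=n^\gamma$. Take $k$ from Proposition~\ref{prop:mean} with $\epsilon=\gamma/8$, and define $\delta$ by $(2k+4)\delta=\gamma/8$. Suppose that $n$ is large and $|\hn_n(\xi)|>n^{-\delta}$. By \eqref{eq:factor} there is $i$ such that, with $B=B_i$ and $n'=n/u_i$,
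\[
\mathbb P(B^{\mathsf T}\xi\in\Omega)\gtrsim n^{-\delta},\qquad\text{where }\Omega=\{\xi':|\hn_{n'}(\xi')|\geq c_1n^{-\delta}\}
\]
and $c_1>0$ is a constant.

The function $\hn_{n'}$ has Lipschitz constant $O(n')$. So $|\hn_{n'}|\gtrsim n^{-\delta}$ on a ball of radius $\eqsim n^{-\delta}/n'$ around each point of $\Omega$. Comparing with Proposition~\ref{prop:mean}, we see that a $1/n'$-separated subset of $\Omega$ has $O(n^{(2k+3)\delta+\epsilon})$ points. Hence $\Omega$ is covered by that many balls of radius $1/n'$. By the pigeonhole principle there is a set $\mathcal B$ of values of $B$, with
\[
\mathbb P(B\in\mathcal B)\gtrsim n^{-(2k+4)\delta-\epsilon}=Y^{-1/4},
\]
such that all the points $B^{\mathsf T}\xi$ with $B\in\mathcal B$ lie in one of these balls.

The columns of the matrices $B-B'$ with $B,B'\in\mathcal B$ span $\R^3$. Otherwise $B^{\mathsf T}v$ would be constant on $\mathcal B$ for some $v\neq0$, contradicting the last assertion of Lemma~\ref{lem:factor}. We thus obtain linearly independent $v_1,v_2,v_3\in\Z^3$ with
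\[
|v_j|\lesssim Y,\qquad\|v_j\cdot\xi\|\lesssim Y/n .
\]
Let $q=|\det(v_1,v_2,v_3)|$. Then $1\leq q\lesssim Y^3$, and Cramer's rule gives $\|q\xi\|\lesssim Y^3/n$. So $H_n(\xi)\lesssim Y^3$, and therefore $H_n(\xi)\leq n^{1/100}$ when $n$ is large.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:error}}
Let $n\in\cN_j$ with $j$ large. We claim that, for some $\delta>0$,
\begin{equation}\label{eq:approx}
\sup_\xi|\widehat{E_n}(\xi)|\lesssim Q_j^{-1/4}+n^{-\delta}.
\end{equation}
All elements of $\cD_j$ are at most $n^{1/10}$. Distinct points of order at most $n^{1/10}$ are $n^{-1/5}$-separated, so at most one term of $\widehat{C_n}(\xi)$ is nonzero.

If $H_n(\xi)>n^{1/100}$, that term is $O(q^{-1/4}(1+n|\xi-\zeta|)^{-1})=O(H_n(\xi)^{-1/4})$. Proposition~\ref{prop:minor} then gives \eqref{eq:approx}.

Otherwise we may write $\xi=\zeta+\beta$ with $\zeta\in\cZ_q$ and $q(1+n|\beta|)\leq n^{1/100}$. Lemma~\ref{lem:major} gives $\hn_n(\xi)=G_n(\zeta)\ds(r\beta)+O(n^{-1/40})$. If $q\in\cD_j$, then $G_n(\zeta)\ds(r\beta)$ is exactly $\widehat{C_n}(\xi)$. If $q\notin\cD_j$, then $\widehat{C_n}(\xi)=0$ and $q>Q_j$, so that $|G_n(\zeta)|\lesssim Q_j^{-1/4}$. This proves \eqref{eq:approx}.

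Finally we dominate the supremum by a square function and use Plancherel's theorem:
\[
\Big\|\sup_{n\in\cN_{\geq i}}|E_nf|\Big\|_{\ell^2}^2\lesssim\sum_{j\geq i}P_j^{8s}\big(Q_j^{-1/2}+e^{-2\delta P_j^4}\big)\|f\|_{\ell^2}^2\lesssim P_i^{-2}\|f\|_{\ell^2}^2 .\qed
\]

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:Weyl} and the corollaries}\label{sec:proofs}

Lemmas~\ref{lem:main} and \ref{lem:error} show that, for all large $i$,
\begin{equation}\label{eq:tail}
\Big\|\sup_{n\in\cN_{\geq i}}|\nu_n*f-C_n^{[i]}f|\Big\|_{\ell^2}\lesssim2^{-i/3}\|f\|_{\ell^2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix one large $i$. Only finitely many $n\in\cN$ lie outside $\cN_{\geq i}$. So \eqref{eq:tail} and Lemma~\ref{lem:main} show that $f\mapsto\sup_{n\in\cN}|\nu_n*f|$ is bounded on $\ell^2$. Convolution with $\Dil_h\nu_n$ acts separately on the cosets of $h\Z^3$, so the dilated measures obey the same bound. Lemma~\ref{lem:Eichler} now gives the theorem for $p=2$. The other exponents follow by interpolation with $\ell^\infty$.
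\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Weyl}]
We have $H_n(\xi)\leq1+n$. Hence \eqref{eq:majordecay} and Proposition~\ref{prop:minor} give $|\hn_n(\xi)|\lesssim H_n(\xi)^{-\delta}$ for all $\xi$. Now apply Lemma~\ref{lem:Eichler}, noting that $H_{n/h}(h\xi)\geq H_n(\xi)/h$ and $H_n\eqsim H_r$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
In three dimensions $S_{4\lambda}=2S_\lambda$. If the powers of $2$ are bounded, then $A_\Lambda^*$ is dominated by finitely many dilates of the operator in Theorem~\ref{thm:main}. The converse is Theorem~\ref{thm:negative}(b).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ergodic}]
We may assume that $\int f=0$. The actions $y\mapsto T^{hy}$ satisfy the same hypothesis as $T$. By Lemma~\ref{lem:Eichler} it is therefore enough to prove that the averages of $f$ against $\nu_n$ tend to $0$ almost everywhere. All our kernels are summable. So Calder\'on's transference principle \cite{Cal68} carries Lemma~\ref{lem:main} and \eqref{eq:tail} over to $L^2(X)$, and we keep the same notation for the transferred operators.

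Fix $i$. By hypothesis, the spectral measure of $f$ has no atom in $W_i^{-1}\Z^3$. Thus $f$ is an $L^2$ limit of functions whose spectrum avoids a neighbourhood of this finite subset of $\T^3$. Each such function is annihilated by $C_n^{[i]}$ for all large $n$. The first inequality of Lemma~\ref{lem:main} now implies that $C_n^{[i]}f\to0$ almost everywhere. Hence \eqref{eq:tail} gives $\|\limsup_n|\nu_n*f|\|_2\lesssim2^{-i/3}\|f\|_2$. Let $i\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:negative}}\label{sec:negative}

By Calder\'on's principle, it suffices to disprove the maximal inequalities for translation actions on compact groups.

\subsection{Spheres that concentrate on sublattices}
The mechanism here is related to Rudin's counterexample for Riemann sums \cite{Rud} and to Bourgain's entropy criterion \cite{Bou88}.

\begin{lemma}\label{lem:sublattice}
Let $d\in\{2,3\}$. Suppose that for arbitrarily large $K$ there are $\lambda\in\Lambda$ and a lattice $L\subset\Z^d$, similar to $\Z^d$ with ratio $K$, such that $\sigma_\lambda(L)\geq1/2$. Then $A_\Lambda^*$ is unbounded on $\ell^p(\Z^d)$ for every $p<\infty$.
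\end{lemma}

\begin{proof}
Fix $m\in\N$, and put $N=2^m-1$ and $\kappa=1/(100N)$. Choose $(\lambda_j,L_j,K_j)$, $1\leq j\leq N$, as in the hypothesis and with $K_{j+1}\geq10r_j/\kappa$, where $r_j=\sqrt{\lambda_j}\geq K_j$. Covering the sphere by $O(1)$ caps, we find unit vectors $v_j$ for which the sets
\[
V_j=\{y\in S_{\lambda_j}\cap L_j:v_j\cdot y\geq0.99\,r_j\}
\]
satisfy $\sigma_{\lambda_j}(V_j)\geq c_d>0$.

We define $\xi_j\in\R^d$ as follows. Start from $v_j/(2r_j)$ and, for $i=j+1,\dots,N$ in turn, move to a nearest point of the lattice dual to $L_i$. The step with index $i$ has length at most $1/K_i$. The growth of the $K_i$ ensures that
\[
\|\xi_j\cdot y\|\leq\kappa\quad(y\in V_i,\ i\neq j),\qquad|\xi_j\cdot y-\tfrac12|\leq0.02\quad(y\in V_j).
\]
Let $y\in\Z^d$ act on $\T^N$ by translation by $(\xi_j\cdot y)_j$. List the nonzero elements of $\F_2^m$ as $h_1,\dots,h_N$, and put
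\[
\Phi(\theta)=\sum_{j:\,\theta_j\in[1/2,1)}h_j .
\]
Then $\Phi$ is uniformly distributed and is independent of $2\theta\bmod1$. The set $A=\Phi^{-1}(0)$ has measure $2^{-m}$.

With probability at least $1/4$, the following all hold: $\Phi(\theta)=h_j$ for some $j$; every coordinate of $\theta$ is more than $\kappa$ away from $\frac12\Z$; and $\theta_j$ is more than $0.02$ away from $\frac12\Z$. For such $\theta$, each $y\in V_j$ moves $\theta_j$ to the other half of the circle and leaves every other coordinate in its own half. So it moves $\theta$ into $A$. The maximal function of $\mathbf 1_A$ is thus at least $c_d$ on a set of measure $1/4$. Letting $m\to\infty$ rules out an $L^p$ bound.
\end{proof}

Part (b) follows, because $4^a\mid\lambda$ implies $S_\lambda\subset2^a\Z^3$ when $d=3$.

For part (a), identify $\Z^2$ with $\Z[i]$. An infinite set $\Lambda$ contains elements with an arbitrarily large prime power factor $\pp^k\,\|\,\lambda$. If $\pp=2$, every point of $S_\lambda$ is divisible by $(1+i)^k$. If $\pp\equiv3\bmod4$, every point is divisible by $\pp^{k/2}$. If $\pp=\pi\bar\pi$ splits, then by complex conjugation at least half of the points are divisible by $\pi^{\lceil k/2\rceil}$. In each case Lemma~\ref{lem:sublattice} applies with a principal ideal $L$ and $K\geq\pp^{k/4}$.

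\subsection{Safe primes}
We prove (c) by using many primes at once in a test of the kind introduced by Zienkiewicz (see \cite{CH}). Let $1\leq p<2$, and choose $0<\epsilon<1$ with $(1+\epsilon)(p-1)<1$. By hypothesis there are arbitrarily large $X$ for which the set $\cK$ of safe primes in $(X,2X]$ has at least $X^{1-\epsilon/2}$ elements. We may assume that $X>b^2$.

For $\pp\in\cK$, the nonzero squares modulo $\pp$ form a group of prime order $\ell_\pp=(\pp-1)/2$, so $b^2$ generates it. The primes $\ell_\pp$ are distinct. Hence, given any nonzero squares $\rho_\pp$, there are infinitely many $j$ with $b^{2j}\equiv\rho_\pp\bmod\pp$ for all $\pp\in\cK$. Along these $j$, Lemmas~\ref{lem:Eichler}, \ref{lem:major} and \ref{lem:local}(b) show that the image of $\sigma_{b^{2j}}$ in $\prod_{\pp\in\cK}\F_\pp^3$ converges to the product of the uniform measures on the spheres $|x|^2=\rho_\pp$.

Take $f=\prod_\pp f_\pp$ on this finite group, where $f_\pp=1+t\mathbf 1_{\{0\}}$ and $t=X^{1+\epsilon}$. The maximal function of $f$ is at least $\prod_\pp M_\pp f_\pp$, where $M_\pp$ is the maximal average over the spheres in $\F_\pp^3$ with $\rho_\pp$ a nonzero square. If $x$ lies on such a sphere $S$ about the origin, then $M_\pp f_\pp(x)\geq1+t/\#S$. There are $\ell_\pp$ such spheres. With respect to normalized counting measure, we get
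\[
\|M_\pp f_\pp\|_p\geq\E M_\pp f_\pp\geq1+\frac{t\ell_\pp}{\pp^3},\qquad\|f_\pp\|_p\leq1+\frac{(1+t)^p}{\pp^3}=1+o(X^{\epsilon-1}).
\]
The ratio of these norms is at least $1+c_2X^{\epsilon-1}$ for a constant $c_2>0$. The product of the ratios over $\pp\in\cK$ tends to infinity with $X$, which proves (c).\qed

\section{Concluding remarks and open questions}\label{sec:conclusion}

\begin{rem}
The set where $H_r\leq X$ has measure $O(X^4r^{-3})$. So Theorem~\ref{thm:Weyl} gives $\|\widehat{\mathbf 1_{S_\lambda}}\|_{p/2}\lesssim r^{1-6/p}$ for $p>8/\delta$. By the $TT^*$ method and Young's inequality, a function $f$ on $\T^3$ with frequencies in $S_\lambda$, $\lambda\in\Lambda_\cS$, then satisfies
\[
\|f\|_{L^p(\T^3)}\lesssim r^{1/2-3/p}\|f\|_{L^2(\T^3)} .
\]
For these eigenvalues and these large $p$, this is the eigenfunction bound conjectured by Bourgain \cite{Bou93}.
\end{rem}

\begin{question}
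Our proof of Theorem~\ref{thm:Weyl} needs the radius to have divisors of many sizes. \emph{Is there a comparable power saving for prime radii, or for squarefree $\lambda$?} Such a bound could be combined with the method of Section~\ref{sec:main} to study the primorial sequences of \cite{Hug} in $\Z^3$.
\end{question}

\begin{question}
By Theorem~\ref{thm:negative}(c), extending Theorem~\ref{thm:main} to any $p<2$ would contradict the expected density of Sophie Germain primes. \emph{Can unboundedness for all $p<2$ be proved unconditionally?}
\end{question}

\begin{question}
\emph{Which sets $\Lambda$ make $A_\Lambda^*$ bounded on $\ell^2(\Z^3)$?} Proposition~\ref{prop:primes} suggests that the answer involves the number of residue classes that $\Lambda$ occupies modulo products of many primes, and not only its size in each $\Z_\pp$.
\end{question}

\end{document}
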